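\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[width=16.5cm,height=23cm]{geometry}
\usepackage{enumerate}
\usepackage[cmtip,all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\colim{\operatornamewithlimits{colim}}
\def\fib{\operatorname{fib}}
\def\Spec{\operatorname{Spec}}
\def\Sing{\operatorname{Sing}}
\def\ZZ{\mathbf{Z}}
\def\AA{\mathbf{A}}
\def\GG{\mathbf{G}}
\def\PP{\mathbf{P}}
\def\Gr{\mathbf{Gr}}
\def\Th{\mathbf{Th}}
\def\SH{\mathbf{SH}}
\def\MGL{\mathbf{MGL}}
\def\one{\mathbf{1}}
\def\cP{\mathcal{P}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\minus{\smallsetminus}
\newcommand{\red}[1]{\overline{#1}}

\begin{document}

\title{Smooth models for motivic spheres and finite motivic spectra}
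\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which motivic spheres have the homotopy type of a smooth scheme, and thereby disprove a conjecture of Asok, Doran and Fasel.
In characteristic zero, a finite motivic spectrum has a smooth affine model after $\PP^{1}$-suspension if and only if its motivic cohomology over all extension fields vanishes in bidegrees $(p,q)$ with $p>2q$.
\end{abstract}

\section{Introduction}

A smooth model of a motivic space is a smooth scheme of the same $\AA^{1}$-homotopy type.
Such homotopy types can be computed one stratum at a time.
If $D$ is a smooth closed subscheme of a smooth scheme $U$, with normal bundle $\cN$,
homotopy purity \cite[Theorem 3.2.23]{MV} provides a cofiber sequence
\[
\xymatrix{
U\minus D \ar[r] & U \ar[r] & \Th(\cN),
}
\]
and the first term is unchanged by passing to an affine bundle.
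R{\"o}ndigs, Spitzweck and {\O}stv{\ae}r \cite{RSO} combine these two facts in an induction over Thom spaces on quaternionic Grassmannians,
and deduce that hermitian $K$-theory is cellular.

We run their argument backwards: the strata are prescribed, and we construct a smooth scheme which has them.
The first outcome is a complete answer to the question of which motivic spheres have smooth models \cite[Question 1]{ADF}.
Define polynomials $F_{r}\in\ZZ[x_{0},\dots,x_{r}]$ by
\[
F_{0}=1+x_{0},
\qquad
F_{r+1}=x_{r}+x_{r+1}F_{r}.
\]

\begin{theorem}
\label{theorem:spheres}
Over any nonzero commutative ring, the sphere $S^{i}\wedge\GG_{m}^{\wedge j}$ has a smooth model if and only if $1\leq i\leq j$ or $(i,j)\in\{(0,0),(0,1)\}$.
For $1\leq i<j$ a model is the hypersurface
\[
u_{1}v_{1}+\dots+u_{i}v_{i}=F_{j-i}(x_{0},\dots,x_{j-i})
\]
in $\AA^{i+j+1}$.
\end{theorem}

Asok, Doran and Fasel show that split affine quadrics are models for $i=j$ and $i=j-1$ \cite[Theorem 2]{ADF}.
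They exclude $i>j$ because the integral motivic cohomology $H^{p,q}$ of a smooth scheme over a field vanishes for $p>2q$ \cite[Proposition 2.3.1]{ADF},
and they conjecture that there is no smooth model for $i<j-1$ \cite[Conjecture 2.3.3]{ADF}.
By Theorem \ref{theorem:spheres} the conjecture holds for $i=0$ and fails in every other case.
After a change of coordinates, the first counterexample is the fourfold $uv=xyz+x+y-1$, a model of $S^{1}\wedge\GG_{m}^{\wedge 3}$.

More generally, Asok, Dubouloz and {\O}stv{\ae}r ask which motivic homotopy types have smooth models \cite[Question 1]{ADO}.
They prove that the class of pointed smooth affine homotopy types is closed under $\PP^{1}$-suspension \cite[Theorem 4]{ADO}.
Our second theorem answers their question up to $\PP^{1}$-suspension.
A motivic spectrum is called \emph{finite} if it lies in the triangulated subcategory generated by the spectra $\Sigma^{p,q}\Sigma^{\infty}X_{+}$ with $X$ smooth,
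and \emph{finite cellular} if it lies in the one generated by the spheres $S^{p,q}$.
Retracts are not added in either case.

\begin{theorem}
\label{theorem:finite}
Let $E$ be a finite motivic spectrum over a field $k$ of characteristic zero.
The following are equivalent.
\begin{enumerate}[(i)]
\item For all large $n$ there is a pointed smooth affine $k$-scheme $X$ with $\Sigma^{\infty}X\simeq\Sigma^{2n,n}E$.
\item $H^{p,q}(E_{K})=0$ for all $p>2q$ and all finitely generated field extensions $K$ of $k$.
\end{enumerate}
If $E$ is finite cellular, it suffices to check {\rm(ii)} for $K=k$.
\end{theorem}

Thus, up to $\PP^{1}$-suspension, the stable homotopy types of smooth affine schemes are closed under homotopy fibers and extensions.
They include every finite complex of cells $S^{p,q}$ with $p\leq 2q$, whatever the attaching maps.
There is also an unstable formulation.
A pointed motivic space is \emph{finite} if it is built from spaces $X_{+}$, with $X$ smooth, by finite homotopy colimits.

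\begin{corollary}
\label{corollary:unstable}
Let $\mathcal{X}$ be a finite pointed motivic space over a field of characteristic zero.
Then $S^{2n,n}\wedge\mathcal{X}$ has a smooth affine model for all large $n$ if and only if $\Sigma^{\infty}\mathcal{X}$ satisfies {\rm(ii)}.
For every $\mathcal{X}$ there is a sphere $S^{p,q}$ such that $S^{p,q}\wedge\mathcal{X}$ has a smooth affine model.
\end{corollary}

The proofs use two geometric constructions.
One exchanges a closed stratum for a smaller one.
It is a form of the affine modifications of Kaliman and Zaidenberg \cite{KZ}, and is close to the deformation spaces in \cite{ADO}.
The other attaches a stratum at infinity, and is modelled on the dilatations in N{\'e}ron's smoothening process \cite[Chapter 3]{BLR}.
Both take morphisms of schemes as input.
We obtain these from stable maps by Atiyah duality and the representability theorem for quadrics of Asok, Hoyois and Wendt \cite{AHW}.
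The example $\GG_{m}\wedge\GG_{m}$ shows that the suspension in Corollary \ref{corollary:unstable} is needed.
We do not bound $n$, and the question without suspension remains open for general spaces.

Section \ref{section:finite} collects facts on finite spectra, Section \ref{section:modifications} contains the two constructions,
Section \ref{section:quadrics} represents stable maps by morphisms, and Section \ref{section:models} proves the results above.

\section{Finite spectra}
\label{section:finite}

Unless stated otherwise, the base is a field $k$ of characteristic zero.
Smooth schemes are separated and of finite type, and a \emph{variety} is a nonempty connected smooth affine $k$-scheme.
We work in the stable $\infty$-category $\SH(k)$ and omit $\Sigma^{\infty}$.
Put $T=\AA^{1}/(\AA^{1}\minus 0)$ and $T^{q}E=\Sigma^{2q,q}E$.
For a smooth scheme $X$ let
\[
\red{X}=\fib(X_{+}\to\one).
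\]
A rational point splits $X_{+}$ as $\red{X}\vee\one$ and identifies $\red{X}$ with the suspension spectrum of the pointed scheme.
We say that $E$ has a \emph{stable model} if $T^{n}E\simeq\red{X}$ for some integer $n$ and some pointed variety $X$.

An affine bundle is a Zariski locally trivial fibration in affine spaces, and is an $\AA^{1}$-equivalence.
Every smooth quasi-projective scheme has a Jouanolou device, that is, an affine bundle over it with affine total space \cite{Jouanolou}.
The purity equivalence is compatible with composition of closed embeddings.
It is defined by a zigzag which is functorial for transversal morphisms of smooth pairs, so it applies to diagrams of such pairs.

We begin with \cite[Theorem 5.2]{Voevodsky}.

\begin{lemma}
\label{lemma:desuspend}
For pointed motivic spaces $\mathcal{X}$ and $\mathcal{Y}$ with $\mathcal{X}$ finite, the group of stable maps $\mathcal{X}\to\mathcal{Y}$ is
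$\colim_{n}[T^{\wedge n}\wedge\mathcal{X},T^{\wedge n}\wedge\mathcal{Y}]$.
\end{lemma}

Call a spectrum \emph{even} if it has a finite filtration whose subquotients are spheres $T^{q}$, $q\in\ZZ$.
The next two lemmas are known, cf.~\cite{DI} and \cite{Riou}.
Both are instances of the induction over Thom spaces used in \cite{RSO}.

\begin{lemma}
\label{lemma:even}
If $G$ is a product of Grassmannians, then $\red{G}$ and its dual are even.
The spectra $\MGL$ and $\MGL/\one$ are filtered colimits of even spectra.
\end{lemma}
\begin{proof}
Filter $G$ by open unions of Schubert cells, starting with an open cell through a given rational point.
Vector bundles on the cells are trivial.
By purity, any Thom space over $G$ is therefore filtered by spheres $T^{q}$, the first of which is the Thom space over the given point.
Apply this to the zero bundle and to the tautological bundles which define $\MGL$.
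Duals of even spectra are even.
\end{proof}

\begin{lemma}
\label{lemma:projective}
Every finite spectrum has a finite filtration with subquotients $\Sigma^{i}T^{q}P_{+}$, where $i,q\in\ZZ$ and $P$ is smooth, projective and connected.
\end{lemma}
\begin{proof}
The spectra with such a filtration form a triangulated subcategory.
Let $P$ be smooth and projective, let $D_{1},\dots,D_{r}$ be smooth divisors with normal crossings, and let $\xi$ be a vector bundle on $P$.
We claim the subcategory contains the Thom space of $\xi$ over $P\minus\bigcup D_{a}$.
For $r=0$ this is $\PP(\xi\oplus\cO)/\PP(\xi)$.
For $r>0$ put $D'=\bigcup_{a<r}D_{a}$ and apply induction to the cofiber sequence
\[
\Th(\xi\vert P\minus(D'\cup D_{r}))\to\Th(\xi\vert P\minus D')\to\Th(\xi\oplus\cO(D_{r})\vert D_{r}\minus D').
\]
Resolution of singularities and Zariski descent now show that it contains $X_{+}$ for all smooth $X$.
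\end{proof}

We also need to pass from motivic cohomology of fields to algebraic cobordism of schemes.

\begin{lemma}
\label{lemma:vanishing}
Let $E$ be a finite spectrum.
\begin{enumerate}[(a)]
\item If $E$ satisfies Theorem \ref{theorem:finite}{\rm(ii)}, then $H^{p,q}(E\wedge X_{+})=0$ for $p>2q$ and all smooth $X$.
\item If $H^{p,q}(E)=0$ for all $p>2q$, then $\MGL^{p,q}(E)=0$ for all $p>2q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Use induction on $\dim X$.
By continuity, a class with $p>2q$ vanishes on a dense open subscheme of $X$.
Stratify the complement by smooth schemes $Z$ with trivial normal bundles.
A stratum of codimension $c$ contributes $H^{p-2c,q-c}(E\wedge Z_{+})$, which is zero.

(b) Since $\MGL$ is connective, $\MGL^{p,q}(E)$ vanishes for $p-q$ large \cite[Corollary 2.4 and \S3]{HoyoisMGL}.
If the claim fails, let $d$ be the largest value of $p-q$ with $p>2q$ and $\MGL^{p,q}(E)\neq 0$.
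Put $M_{r}=\MGL/(a_{1},\dots,a_{r})$, where the $a_{r}$ are polynomial generators of the Lazard ring.
There are exact sequences
\[
M_{r-1}^{p+2r,q+r}(E)\to M_{r-1}^{p,q}(E)\to M_{r}^{p,q}(E)\to M_{r-1}^{p+2r+1,q+r}(E).
\]
By induction on $r$ they give $\MGL^{p,q}(E)\cong M_{r}^{p,q}(E)$ whenever $p>2q$ and $p-q\geq d$.
The colimit of the $M_{r}$ represents motivic cohomology by the Hopkins--Morel theorem \cite{HoyoisMGL}.
As $E$ is compact, this contradicts the hypothesis.
\end{proof}

Let $\cP$ be the class of spectra which have a filtration as in Lemma \ref{lemma:projective} with all $i\leq 0$.
It is closed under $\Sigma^{-1}$ and extensions, hence under fibers, and under smash products with even spectra.
The next proof uses Bondarko's weight decompositions \cite{Bondarko} for $\MGL$-modules and ends with a cancellation argument in the manner of \cite{Thomason}.
A related use of $\MGL$ is made in \cite{BKWX}.

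\begin{proposition}
\label{proposition:weights}
A finite spectrum $E$ satisfying Theorem \ref{theorem:finite}{\rm(ii)} lies in $\cP$.
For finite cellular $E$ the case $K=k$ suffices.
\end{proposition}
\begin{proof}
Let $\widehat{\cP}$ be the class of spectra $F$ such that every map from a compact spectrum to $F$ factors through an object of $\cP$.
It contains $\cP$ and is closed under retracts and filtered colimits.
It is also closed under extensions $F'\to F\to F''$.
Indeed, given $C\to F$ with $C$ compact, factor $C\to F''$ through some $A''\in\cP$.
The fiber $C'$ of $C\to A''$ is compact, so $C'\to F'$ factors through some $A'\in\cP$.
Then $C\to F$ factors through the pushout of $A'\leftarrow C'\to C$, which is an extension of $A''$ by $A'$.

We first show $\MGL\wedge E\in\widehat{\cP}$.
If $P$ is smooth projective of dimension $d$, Atiyah duality and the Thom isomorphism give
\begin{equation}
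\label{equation:modulemaps}
[\MGL\wedge F,\MGL\wedge\Sigma^{i}T^{q}P_{+}]_{\MGL}\cong\MGL^{2(q+d)+i,q+d}(F\wedge P_{+}).
\end{equation}
Filter $E$ as in Lemma \ref{lemma:projective}, using only $P=\Spec k$ in the cellular case, and smash with $\MGL$.
Motivic cohomology of smooth schemes vanishes for $p>2q$ \cite[Theorem 19.3]{MVW}.
By Lemma \ref{lemma:vanishing}(b), the group \eqref{equation:modulemaps} is thus zero for $i>0$ and $F=T^{q'}P'_{+}$ with $P'$ smooth.
Hence if a subquotient with $i>0$ is immediately followed by one with $i\leq 0$, their extension splits and we may interchange them.
This yields a cofiber sequence of $\MGL$-modules
\[
M_{\leq 0}\to\MGL\wedge E\to M_{>0},
\]
whose outer terms are filtered by the subquotients with $i\leq 0$ and $i>0$, respectively.
The second map is zero by \eqref{equation:modulemaps} for $F=E$ and Lemma \ref{lemma:vanishing}.
So $\MGL\wedge E$ is a retract of $M_{\leq 0}$, which lies in $\widehat{\cP}$ by Lemma \ref{lemma:even}.

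Now $\Sigma^{-n}E\in\cP$ for large $n$, and the hypothesis on $E$ passes to $\Sigma^{-1}E$.
By descending induction we may assume $\Sigma^{-1}E\in\cP$.
Lemma \ref{lemma:even} and the cofiber sequence
\[
(\MGL/\one)\wedge\Sigma^{-1}E\to E\to\MGL\wedge E
\]
show $E\in\widehat{\cP}$.
Being compact, $E$ is the image of an idempotent $e$ on an object of $\cP$.
Then $E\vee\Sigma^{-1}E\simeq\fib(1-e)$ lies in $\cP$, and so does the fiber $E$ of its projection to $\Sigma^{-1}E$.
\end{proof}

\section{Affine modifications}
\label{section:modifications}

A morphism from a smooth scheme to $\AA^{c}$ is \emph{transverse} if it is smooth along its zero fiber.
The zero fiber is then called a \emph{complete intersection}, and its normal bundle is trivialized.
The first lemma holds unstably, over a field or over $\ZZ$.

\begin{lemma}
\label{lemma:exchange}
Let $U$ be smooth and $c\geq 1$.
Suppose $w\colon U\to\AA^{c}$ and $(w,g)\colon U\to\AA^{c}\times\AA^{r}$ are transverse, with zero fibers $D$ and $C$.
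Regard $\AA^{rc}$ as the space of $r\times c$ matrices and put
\[
U'=\{(x,u)\in U\times\AA^{rc}\mid g(x)=u\,w(x)\}.
\]
Then $g-uw$ is transverse, $w$ is transverse on $U'$ with zero fiber $C\times\AA^{rc}$, and $U'\to U$ is an affine bundle over $U\minus D$.
The square given by purity
\[
\xymatrix{
U'_{+} \ar[r]\ar[d] & T^{\wedge c}\wedge C_{+} \ar[d] \\
U_{+} \ar[r] & T^{\wedge c}\wedge D_{+}
}
\]
induces an equivalence between the cofibers of the vertical maps.
\end{lemma}
\begin{proof}
Where $w\neq 0$, the equations are affine linear in $u$ with surjective linear part.
The preimage of $D$ is $C\times\AA^{rc}$.
Along it the differentials of $g-uw$ and $w$ are $dg-u\,dw$ and $dw$, which are independent by hypothesis.
Thus $U'\to U$ is a transversal morphism of pairs which is an equivalence on the open complements.
Compare the two purity cofiber sequences.
\end{proof}

Suppose $U$ is an affine space over $k$.
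Then $U'$ is a variety with a rational point, since its dense open subscheme $w\neq 0$ is an affine bundle over a dense open subscheme of $U$.
Lemma \ref{lemma:exchange} gives
\begin{equation}
\label{equation:exchange}
\red{U'}\simeq T^{c}\fib(C_{+}\to D_{+}).
\end{equation}
Every morphism of varieties can be brought into this position by a standard argument, cf.~\cite{MohanKumar}.

\begin{lemma}
\label{lemma:presentation}
For a morphism of varieties $C\to D$ there is a vector bundle over $C$ whose total space is isomorphic over $D$ to a complete intersection in some $D\times\AA^{m}$.
\end{lemma}
\begin{proof}
Embed $C$ in $D\times\AA^{n}$ with normal bundle $\cN$.
Choose vector bundles $V$ and $V'$ such that $\cN\oplus V$ is trivial and $V\oplus V'=\cO^{n'}$.
The total space $C'$ of $V'$ has trivial normal bundle in $D\times\AA^{n+n'}$.
Let $I$ be its ideal, and lift a basis of $I/I^{2}$ to a tuple $g$ in $I$.
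Nakayama's lemma gives $\varepsilon\in 1+I$ with $\varepsilon I\subset(g)$.
The zero scheme of $g$ is the disjoint union of $C'$, where $\varepsilon=1$, and a part where $\varepsilon=0$.
With one more coordinate $s$, the morphism $(g,\varepsilon s+1-\varepsilon)$ is transverse with zero fiber $C'\times 0$.
\end{proof}

A \emph{collapse} $X'\dashrightarrow X$ of codimension $c$ between varieties consists of a smooth closed subscheme $Z\subset X'$ of codimension $c$,
a trivialization of its normal bundle, and a smooth morphism $Z\to X$.
By purity it induces an unstable map $X'_{+}\to T^{\wedge c}\wedge X_{+}$.
Collapses compose by fiber product, compatibly with the induced maps.
We say that a stable map $\iota\colon E\to X_{+}$ is \emph{realized} by such a collapse if $X'$ has a rational point and
some equivalence $\red{X'}\simeq T^{c}E$ turns the induced map $\red{X'}\to T^{c}X_{+}$ into $T^{c}\iota$.
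In that case $E$ has a stable model.

\begin{lemma}
\label{lemma:collapse}
\begin{enumerate}[(a)]
\item For a variety $X$, the map $\red{X}\to X_{+}$ is realized in every codimension $n\geq 1$.
\item For a morphism of varieties $C\to D$, the map $\fib(C_{+}\to D_{+})\to C_{+}$ is realized.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma \ref{lemma:presentation} we may assume $X$ is the zero fiber of a transverse morphism $g$ on $\AA^{m}$.
Apply \eqref{equation:exchange} to $U=\AA^{m}\times\AA^{n}$, with $w$ the second projection.

(b) Replace $D$ by a vector bundle which is a complete intersection $w=0$ in $\AA^{m}$ of positive codimension, and compose with the zero section.
Then replace $C$ by a vector bundle which is a complete intersection $g=0$ in $D\times\AA^{m'}$.
Extend $g$ to $U=\AA^{m+m'}$ and apply \eqref{equation:exchange}.
\end{proof}

Iterating the construction gives fibers of maps into desuspensions.
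Let $\partial\AA^{j}$ be the union of the faces $t_{i}=0$ and $t_{i}=1$, formed in presheaves.
Then $\AA^{j}/\partial\AA^{j}=(\AA^{1}/\{0,1\})^{\wedge j}\simeq S^{j}$.

\begin{proposition}
\label{proposition:cube}
Let $U$ and $W$ be varieties, with $W$ a complete intersection in affine space, and let $W^{\circ}\subset W$ be open.
Suppose $j\geq 1$ and $\psi\colon U\times\AA^{j}\to W$ sends $U\times\partial\AA^{j}$ into $W^{\circ}$.
Then the fiber of the induced map $U_{+}\to\Sigma^{-j}(W/W^{\circ})$ has a stable model.
\end{proposition}
\begin{proof}
Let $J$ be a finite set.
By a \emph{$J$-system} we mean polynomials $f_{1},\dots,f_{c}$ on an affine space, $c\geq 1$, with labels $L(a)\subset J$,
such that the tuple $(f_{a})_{L(a)\subset I}$ is transverse for every $I\subset J$.
Its zero fibers $V_{I}$ form a cube of closed embeddings.
We claim that for $J\neq\emptyset$ the total fiber of the cube $I\mapsto\red{V_{I}}$ has a stable model.

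Choose $l\in J$ and put $J'=J\minus\{l\}$.
Introduce variables $w_{1},\dots,w_{c}$, and variables $u_{ab}$ for $l\in L(a)$ and $1\leq b\leq c$.
Define
\[
f'_{a}=
\begin{cases}
f_{a}-w_{a} & l\notin L(a), \\
f_{a}-\sum_{b}u_{ab}w_{b} & l\in L(a),
\end{cases}
\qquad
L'(a)=L(a)\minus\{l\}.
\]
For $I\subset J'$, the equations $f_{a}=w_{a}$ with $L(a)\subset I$ define an affine space $A_{I}$ in the old variables and $w$.
On it $w$ is transverse with zero fiber $V_{I}$.
If $g$ consists of the $f_{a}$ with $l\in L(a)\subset I\cup\{l\}$, then $(w,g)$ is transverse with zero fiber $V_{I\cup\{l\}}$.
The new zero fiber $V'_{I}$ is the product of the resulting modification of $A_{I}$ with the affine space of the unused variables $u_{ab}$.
By Lemma \ref{lemma:exchange} the $f'_{a}$ form a $J'$-system, and
\[
\red{V'_{I}}\simeq T^{c}\fib(\red{V_{I\cup\{l\}}}\to\red{V_{I}}).
\]
All morphisms between the $V'_{I}$ and the $A_{I}$ commute with $w$, so this is an equivalence of $J'$-cubes.
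Thus the new total fiber is $T^{c}$ times the old one.
If $J'$ is empty, $V'_{\emptyset}$ is a variety with a rational point.
The claim follows by induction on $J$.

Now take $J=\{0,\dots,j\}$.
By Lemma \ref{lemma:presentation} applied to $\psi$, a vector bundle over $U\times\AA^{j}$ is a complete intersection $g=0$ in $W\times\AA^{m}$.
Let $h$ be a tuple of functions with zero set $W\minus W^{\circ}$.
Extend $g$, $h$ and the coordinates $t_{i}$ to polynomials on the ambient affine space, and introduce tuples of variables $v^{1},\dots,v^{j}$.
Consider the following equations and labels, for $1\leq i\leq j$:
\[
\begin{array}{c|c|c|c}
\text{the equations of }W & v^{i}\cdot h-1 & g & t_{i}(1-t_{i}) \\ \hline
\emptyset & \{i\} & \{0\} & \{0,i\}
\end{array}
\]
The equation $v^{i}\cdot h=1$ defines an affine bundle over $W^{\circ}$, and $\psi$ sends the faces into $W^{\circ}$.
Hence this is a $J$-system.
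For $I\subset\{1,\dots,j\}$, the scheme $V_{I\cup\{0\}}$ projects by an $\AA^{1}$-equivalence to the locus in $U\times\AA^{j}$ where $t_{i}\in\{0,1\}$ for all $i\in I$.
Likewise $V_{I}$ projects by an $\AA^{1}$-equivalence to $W^{\circ}$ if $I\neq\emptyset$, and to $W$ if $I=\emptyset$.
These two $j$-cubes have total cofibers $\Sigma^{j}U_{+}$ and $W/W^{\circ}$, and the map between them is induced by $\psi$.
Passing to reduced spectra does not change the total fiber, which is therefore the fiber in the statement.
\end{proof}

The second construction adds a divisor at infinity.
It produces a cofiber rather than a fiber.

\begin{proposition}
\label{proposition:attach}
Let $U$ be a variety and $W$ a pointed variety which is a complete intersection in affine space.
For every morphism $\psi\colon U\times\GG_{m}\to W$, the cofiber of the induced map $U_{+}\wedge\red{\GG_{m}}\to\red{W}$ has a stable model.
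\end{proposition}
\begin{proof}
Let $W$ be the zero fiber of a transverse morphism $f\colon\AA^{m}\to\AA^{r}$.
By Lemma \ref{lemma:presentation} we may assume $U$ is the zero fiber of a transverse morphism $g\colon\AA^{n}\to\AA^{c}$.
Put $R=k[x_{1},\dots,x_{n},t^{\pm 1}]$ and lift $\psi$ to $\Psi\in R^{m}$.
Modulo $g$ we have $f(\Psi)=0$, and the Jacobian matrix of $f$ at $\Psi$ has a right inverse.
Lift this inverse to an $m\times r$ matrix $\Lambda$ over $R$.
For tuples of variables $a$, $b$ and $\gamma$ of lengths $r$, $m$ and $c$, Taylor expansion gives
\[
f(\Psi+\Lambda a+b)=a+H(g,a,b),
\]
where the entries of $H(\gamma,a,b)$ lie in the ideal $(\gamma,b)+(a)^{2}$ of $R[\gamma,a,b]$.
Let $M\geq 1$ exceed the order of the pole at $t=0$ of every coefficient of $H$.
Then
\[
h=a+t^{-M}H(t^{2M}\gamma,t^{M}a,t^{2M}b)
\]
is polynomial in $t$ and congruent to $a$ modulo $t$.
Define
\[
\mathcal{W}=\{(t,x,\gamma,a,b)\mid g(x)=t^{2M}\gamma,\ h=0\}.
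\]
At $t=0$ the equations become $g(x)=0$ and $a=0$.
So $t\colon\mathcal{W}\to\AA^{1}$ is smooth along its zero fiber, which is $U\times\AA^{c+m}$.
Where $t\neq 0$ we may eliminate $\gamma$ and replace $b$ by the coordinate $y=\Psi+t^{M}\Lambda a+t^{2M}b$.
Since $t^{M}h=f(y)$ there, this open subscheme is $\GG_{m}\times\AA^{n+r}\times W$.

Glue $\mathcal{W}$ to $\AA^{1}\times\AA^{n+r}\times W$, with first coordinate $t^{-1}$.
The result $\widetilde{W}$ is smooth, connected and affine over $\PP^{1}$, and it has a rational point.
The complement of the divisor $t=0$ projects to $W$ by an $\AA^{1}$-equivalence.
Setting $\gamma=a=b=0$ defines a morphism $U\times\AA^{1}\to\widetilde{W}$ which commutes with $t$.
It is an $\AA^{1}$-equivalence on the divisors $t=0$, and on their complements it lifts $\psi$.
By purity, the square
\[
\xymatrix{
(U\times\GG_{m})_{+} \ar[r]\ar[d]_{\psi} & (U\times\AA^{1})_{+} \ar[d] \\
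W_{+} \ar[r] & \widetilde{W}_{+}
}
\]
induces an equivalence on horizontal cofibers, so it is cocartesian in $\SH(k)$.
The fiber of the top map is $U_{+}\wedge\red{\GG_{m}}$.
Hence a Jouanolou device of $\widetilde{W}$ is the required model.
\end{proof}

\section{Quadrics and duality}
\label{section:quadrics}

For $N\geq 2$ consider
\[
Q=Q_{2N}=\{(x,y,z)\in\AA^{N}\times\AA^{N}\times\AA^{1}\mid x\cdot y=z(1-z)\}.
\]
The morphism $x\colon Q\to\AA^{N}$ is smooth.
Let $Q^{+}\cong\AA^{N}$ be the locus $x=0$, $z=1$.
Its complement $Q^{\circ}$ is $\AA^{1}$-contractible \cite[Theorem 3.1.1]{ADF}, so that $Q\simeq Q/Q^{\circ}\simeq T^{\wedge N}$.
We point $Q$ by the origin.

\begin{lemma}
\label{lemma:naive}
Let $U$ be smooth and affine, and let $j\geq 0$.
Every unstable pointed map $U_{+}\wedge\AA^{j}/\partial\AA^{j}\to Q$ is represented by a morphism $U\times\AA^{j}\to Q$ which sends $U\times\partial\AA^{j}$ to the base point.
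\end{lemma}
\begin{proof}
By \cite[Theorem 4.2.2]{AHW}, the simplicial set $\Sing Q(U)=Q(U\times\Delta^{\bullet})$ is weakly equivalent to the motivic mapping space from $U$ to $Q$.
This settles $j=0$.

The proof of that theorem rests on two facts \cite[\S\S3.1, 3.3]{AHW}.
The orbit map $SO_{2N+1}\to Q$ is a Zariski locally trivial $SO_{2N}$-torsor, and Nisnevich locally trivial $SO_{2N}$-torsors on $U\times\Delta^{n}$ are extended from $U$.
Thus a simplex of $\Sing Q(U)$ lifts to $SO_{2N+1}$ as soon as one of its vertices does.
The orbit of the base point under the simplicial group $\Sing SO_{2N+1}(U)$ is therefore a union of components, and as an orbit it is a Kan complex.
So our map is represented by a morphism $U\times\Delta^{j}\to Q$ sending all faces to the base point.

Precompose with the morphism $\AA^{j}\to\Delta^{j}$ given by $(1-t_{1},\,t_{1}(1-t_{2}),\,\dots,\,t_{1}\dotsm t_{j})$.
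On the face $t_{1}=1$ this is the analogous morphism to the zeroth face of $\Delta^{j}$.
It sends the union of the other faces to the zeroth horn, and both of these are $\AA^{1}$-contractible.
By induction on $j$ it induces an equivalence $\AA^{j}/\partial\AA^{j}\to\Delta^{j}/\partial\Delta^{j}$.
\end{proof}

\begin{lemma}
\label{lemma:evencofiber}
Let $E'\to E$ be a map with even cofiber.
If $E\to X_{+}$ is realized, then so is the composite $E'\to X_{+}$.
If $E$ has a stable model, then so does $E'$.
\end{lemma}
\begin{proof}
By induction on the number of cells we may assume the cofiber is a sphere.
Since collapses compose, both claims reduce to the following:
for a pointed variety $X$ and a map $\beta\colon\red{X}\to T^{q}$, the map $\fib(\beta)\to X_{+}$ is realized.

Extend $\beta$ to $X_{+}$.
By Lemma \ref{lemma:desuspend} it comes from an unstable map $T^{\wedge n}\wedge X_{+}\to T^{\wedge N}$ with $n\geq 1$ and $N=n+q\geq 2$.
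Let $X'\dashrightarrow X$ be the collapse of codimension $n$ from Lemma \ref{lemma:collapse}(a).
By Lemma \ref{lemma:naive} the composite $X'_{+}\to T^{\wedge N}$ is represented by a morphism $X'\to Q$.
It induces $T^{n}\beta$ on reduced spectra, so Lemma \ref{lemma:collapse}(b) finishes the proof.
\end{proof}

Next we turn collapses into morphisms.
The way a subscheme with trivialized normal bundle determines a morphism to a quadric is taken from the theory of Euler class groups \cite{AF}.
Let $Y$ be the zero fiber of a transverse morphism $f\colon\AA^{n}\to\AA^{e}$, and define
\begin{equation}
\label{equation:W}
W=\{(a,u,x,y,z)\in\AA^{n}\times\AA^{e}\times\AA^{N}\times\AA^{N}\times\AA^{1}\mid u\cdot f(a)+x\cdot y=z(1-z)\}.
\end{equation}
This is a pointed variety and a complete intersection, and it is smooth over $\AA^{n}\times\AA^{N}$ via $(a,x)$.
The locus $f(a)=0$ is $W_{0}=Y\times\AA^{e}\times Q$.
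Let $W^{+}=Y\times\AA^{e}\times Q^{+}$ and $W^{\circ}=W\minus W^{+}$.
The morphism $W^{\circ}\to\AA^{n}\times\AA^{N}$ is an affine bundle over $Y\times 0$ and also over its complement.
By purity it is a stable equivalence.
Hence
\begin{equation}
\label{equation:Wtype}
\red{W}\simeq W/W^{\circ}\simeq T^{e}(Y_{+}\wedge Q/Q^{\circ})\simeq T^{e+N}Y_{+}.
\end{equation}

\begin{lemma}
\label{lemma:lift}
Let $U$ be a variety, $Z\subset U$ a smooth closed subscheme with trivialized normal bundle of rank $e$, and $(g,\varphi)\colon Z\to Y\times Q$ a morphism.
Put $Z_{1}=\varphi^{-1}(Q^{+})$.
There is a morphism $\psi\colon U\to W$ with $\psi^{-1}(W^{+})=Z_{1}$ such that purity identifies $U/(U\minus Z_{1})\to W/W^{\circ}$ with the $T^{\wedge e}$-suspension of
\[
(g,\varphi)\colon Z/(Z\minus Z_{1})\to Y_{+}\wedge Q/Q^{\circ}.
\]
\end{lemma}
\begin{proof}
Let $I$ be the ideal of $Z$, and let the tuple $h$ lift the given basis of $I/I^{2}$.
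Extend $g$ to $a_{0}\colon U\to\AA^{n}$.
Along $g$ the Jacobian matrix of $f$ has a right inverse, which we lift to a matrix $\Lambda$ on $U$.
Then $a=a_{0}+\Lambda(h-f(a_{0}))$ extends $g$ and satisfies $f(a)\equiv h$ modulo $I^{2}$.
Choose $\varepsilon\in 1+I$ with $\varepsilon I\subset(f(a))$, and extend the coordinates $x,y,z$ of $\varphi$ to $U$.
Modulo $f(a)$ the element $\varepsilon$ is idempotent, and
\[
\varepsilon z(1-\varepsilon z)\equiv\varepsilon z(1-z)\equiv x\cdot\varepsilon y.
\]
So there is a tuple $u$ such that $\psi=(a,u,x,\varepsilon y,\varepsilon z)$ maps $U$ to $W$.
The preimage of $W^{+}$ lies in the neighborhood $\varepsilon\neq 0$ of $Z$.
On this neighborhood $\psi$ is transversal to $W_{0}$ with preimage $Z$, and it respects the trivializations of the normal bundles.
Its restriction to $Z$ is $(g,u,\varphi)$.
The claim follows from excision and the naturality of purity.
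\end{proof}

We use Atiyah duality in the following form.
Let $P\subset G$ be a closed embedding of smooth projective schemes with normal bundle $\cN$, and let $\cT$ be the tangent bundle of $G$.
The dual of $G_{+}$ is $\Th(-\cT)$ \cite{Riou}.
Let $\delta\colon\one\to\Th(-\cT)$ be dual to $G_{+}\to\one$, and let $\delta_{P}$ be its composite with the purity map to $\Theta=\Th(\cN-\cT\vert P)$.
Write $\Delta\colon\Theta\to\Theta\wedge P_{+}$ for the Thom diagonal.

\begin{lemma}
\label{lemma:duality}
Every map $\alpha\colon E\to T^{q}P_{+}$ is a composite
\[
E\xrightarrow{\ \delta_{P}\ }E\wedge\Theta\xrightarrow{\ \Delta\ }E\wedge\Theta\wedge P_{+}\xrightarrow{\ \beta\ }T^{q}P_{+}
\]
for some $\beta\colon E\wedge\Theta\to T^{q}$.
\end{lemma}
\begin{proof}
We may assume $q=0$.
Let $i$ be the embedding, and let $\pi$ and $p$ be the structure morphisms of $G$ and $P$.
Ambidexterity and purity are $\SH(k)$-linear equivalences $\pi_{\ast}\simeq\pi_{\sharp}\Sigma^{-\cT}$ and $\pi_{\sharp}i_{\ast}\simeq p_{\sharp}\Sigma^{\cN}$ \cite[\S\S5--6]{HoyoisSix}.
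They combine to $p_{\ast}\simeq p_{\sharp}\Sigma^{\cN-\cT}$, and under them the units $\one\to\pi_{\ast}\one\to\pi_{\ast}i_{\ast}\one$ compose to $\delta_{P}$.
By the adjunction between $p^{\ast}$ and $p_{\ast}$, we have $\alpha=p_{\sharp}(\chi)\circ(E\wedge\delta_{P})$ for some $\chi\colon\Sigma^{\cN-\cT}p^{\ast}E\to p^{\ast}\one$.
Let $\beta$ correspond to $\chi$ under the adjunction between $p_{\sharp}$ and $p^{\ast}$.
Applying $p_{\sharp}$ to the unit of the latter adjunction gives the Thom diagonal, so $p_{\sharp}(\chi)=(\beta\wedge P_{+})\circ\Delta$.
\end{proof}

\begin{proposition}
\label{proposition:represent}
Let $(B,\partial B)$ be $(\GG_{m},\emptyset)$ or $(\AA^{j},\partial\AA^{j})$ with $j\geq 0$.
Let $X$ be a pointed variety, $P$ a connected smooth projective scheme, and
\[
\alpha\colon X_{+}\wedge B/\partial B\to T^{q}P_{+}
\]
a stable map.
There are a pointed variety $U$, a variety $W$ of the form \eqref{equation:W}, and a morphism $\psi\colon U\times B\to W$ sending $U\times\partial B$ into $W^{\circ}$, with the following property.
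For some $m$ and some equivalences $\red{U}\simeq T^{m}X_{+}$ and $W/W^{\circ}\simeq T^{m+q}P_{+}$, the induced map $\red{U}\wedge B/\partial B\to W/W^{\circ}$ is $T^{m}\alpha$.
\end{proposition}
\begin{proof}
We treat the factors in Lemma \ref{lemma:duality} separately: $\delta_{P}$ will come from a collapse and $\beta$ from a morphism.

Embed $P$ in $\PP^{n}$.
The normal bundle is globally generated, so it is pulled back from a Grassmannian $\Gr$.
For the resulting embedding of $P$ in $G=\PP^{n}\times\Gr$, the class of $\cN$ lies in the image of $K_{0}(G)$.
Let $\widetilde{G}$ be a Jouanolou device of $G$ and $\widetilde{P}$ the preimage of $P$.
Since both are affine, there are vector bundles $V$ and $\nu$ on $\widetilde{G}$ with trivializations
\[
\cN\oplus V\cong\cO^{c}\ \text{ on }\widetilde{P},
\qquad
\nu\oplus V\oplus\cT\cong\cO^{M}\ \text{ on }\widetilde{G}.
\]
Thus $\Th(\nu\oplus V)\simeq T^{M}\Th(-\cT)$ and $\Th(\nu\vert\widetilde{P})\simeq T^{M-c}\Theta$.
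Choose $\beta$ for $\alpha$ as in Lemma \ref{lemma:duality}.
After adding a trivial summand of large rank to $\nu$, Lemma \ref{lemma:desuspend} lets us assume that $T^{M-c}\beta$ is an unstable map
\begin{equation}
\label{equation:beta}
X_{+}\wedge B/\partial B\wedge\Th(\nu\vert\widetilde{P})\to T^{\wedge N},
\qquad N=q+M-c\geq 2.
\end{equation}

Let $G'\to\widetilde{G}$ be the bundle of quadrics $y(x)=z(1-z)$, where $x$ lies in $\nu\oplus V$ and $y$ in its dual.
Let $G^{+}$ be the locus $x=0$, $z=1$.
Its complement is a Zariski locally trivial bundle over $\widetilde{G}$ with the contractible fiber $Q^{\circ}$.
So the projection and the purity map for $G^{+}$ give
\[
\red{G'}\simeq\red{G}\vee\Th(\nu\oplus V).
\]
Let $s\colon T^{M}\to\red{G'}$ be $T^{M}\delta$ followed by the inclusion of the second summand.
Its cofiber is the sum of $\red{G}$ and $T^{M}$ times the dual of $\red{G}$, and is even by Lemma \ref{lemma:even}.
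By Lemma \ref{lemma:evencofiber}, the map $s\colon T^{M}\to G'_{+}$ is realized.

Let $Z\subset G'$ be the locus over $\widetilde{P}$ where the $V$-component of $x$ vanishes.
It is a variety whose normal bundle $\cN\oplus V$ is trivialized, so it defines a collapse $G'\dashrightarrow Z$ of codimension $c$.
Composing with $s$ gives a map $\sigma\colon T^{M-c}\to Z_{+}$, which is realized by a collapse $R\dashrightarrow Z$.
The subscheme $Z\cap G^{+}$ is a vector bundle over $\widetilde{P}$.
Its normal bundle is $\nu$ in $Z$ and $\cN$ in $G^{+}$.
We obtain an unstable map
\[
\rho\colon Z_{+}\to\Th(\nu\vert\widetilde{P}),
\]
compatible with the diagonals over $\widetilde{P}$.
Factoring the purity map for $Z\cap G^{+}\subset G'$ through $Z$ and through $G^{+}$ shows $\rho\sigma=T^{M-c}\delta_{P}$.

The fiber of $(X\times R)_{+}\to X_{+}$ is $X_{+}\wedge\red{R}$.
Apply Lemma \ref{lemma:collapse}(b) to this projection, and compose with $X\times R\dashrightarrow X\times Z$.
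We obtain a collapse $U\dashrightarrow X\times Z$ which realizes $X_{+}\wedge\sigma$.
By Lemma \ref{lemma:collapse}(a) its codimension $e$ can be made arbitrarily large.
By Lemma \ref{lemma:presentation} we may thus assume that a vector bundle $Y$ over $\widetilde{P}$ is a complete intersection of codimension $e$ in an affine space.
Let $g\colon Z\to Y$ be the projection to $\widetilde{P}$ followed by the zero section.

By Lemma \ref{lemma:naive}, the composite of $\rho$ and \eqref{equation:beta} is represented by a morphism $\varphi\colon X\times Z\times B\to Q$ sending $X\times Z\times\partial B$ to the base point.
For $B=\GG_{m}$ this is the case $j=0$ of that lemma for $X\times Z\times\GG_{m}$.
Let $Z'\subset U$ be the closed subscheme of the collapse $U\dashrightarrow X\times Z$.
Pull $(g,\varphi)$ back to $Z'\times B$, and apply Lemma \ref{lemma:lift} to $Z'\times B\subset U\times B$.
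The resulting morphism $\psi$ sends $U\times\partial B$ into $W^{\circ}$.
Under \eqref{equation:Wtype} it induces the collapse followed by $(g,\varphi)$.
On $\red{U}\wedge B/\partial B$ this is the composite in Lemma \ref{lemma:duality}, suspended by $T^{m}$ with $m=e+M-c$.
\end{proof}

\section{Smooth models}
\label{section:models}

It remains to prove the results of the introduction.
Of the preceding sections, the proof for spheres uses only Lemma \ref{lemma:exchange}.

\begin{proof}[Proof of Theorem \ref{theorem:spheres}]
For existence we may work over $\ZZ$.
The spheres $S^{0}$ and $\GG_{m}$ are smooth schemes, and the case $i=j$ is \cite[Theorem 2]{ADF}.
For $r\geq 1$ let $Y_{r}\subset\AA^{r+1}$ be the zero scheme of $F_{r}$, pointed by the origin.
We claim that $F_{r}$ is transverse and that there is an unstable equivalence
\begin{equation}
\label{equation:Y}
S^{1}\wedge Y_{r}\simeq S^{1}\wedge\GG_{m}^{\wedge r}.
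\end{equation}
For $r=1$ this holds because $F_{1}=(1+x_{0})(1+x_{1})-1$.
Assume it for $r$.
The ideal $(F_{r},x_{r})$ equals $(x_{r-1},x_{r})$, so $(F_{r},-x_{r})$ is transverse with zero fiber $\AA^{r-1}$.
Apply Lemma \ref{lemma:exchange} to $U=\AA^{r+1}$, $w=F_{r}$ and $g=-x_{r}$.
Then $U'=Y_{r+1}$, and $F_{r+1}$ is transverse.
Since $U$ and $\AA^{r-1}$ are contractible, the two cofibers in the lemma are $S^{1}\wedge Y_{r+1}$ and $T\wedge Y_{r}\simeq\GG_{m}\wedge S^{1}\wedge Y_{r}$.
This proves \eqref{equation:Y}.

Let $1\leq i<j$ and $r=j-i$, and let $X$ be the hypersurface $u\cdot v=F_{r}$.
The morphism $u\colon X\to\AA^{i}$ is smooth, has the section $v=x=0$, and is an affine bundle over $\AA^{i}\minus 0$.
By \cite[Theorem 2]{ADO}, a scheme with such a morphism to $\AA^{i}$ is equivalent to the $i$-fold $\PP^{1}$-suspension of the zero fiber.
Here the zero fiber is $Y_{r}\times\AA^{i}$.
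Since $i\geq 1$, \eqref{equation:Y} gives
\[
X\simeq S^{i}\wedge\GG_{m}^{\wedge i}\wedge Y_{r}\simeq S^{i}\wedge\GG_{m}^{\wedge j}.
\]

Nonexistence for $i>j$ is \cite[Proposition 2.3.1]{ADF}.
This leaves $\mathcal{G}=\GG_{m}^{\wedge j}$ with $j\geq 2$, and by base change we may assume the base is an algebraically closed field $k$.
On a connected smooth scheme, a section of the Nisnevich sheaf $\mathcal{G}$ is either the base point or a $j$-tuple of units, none of which is identically $1$.
Indeed, the last condition can be checked at the generic point, so this description defines a sheaf.
In particular $\mathcal{G}$ is $\AA^{1}$-invariant, as are the sheaves $S^{0}$ and $\GG_{m}$.
Maps into these three sheaves in the homotopy category are therefore maps of sheaves.
Every map $\mathcal{G}\to S^{0}$ is constant.
So is every map $\mathcal{G}\to\GG_{m}$, because for $j\geq 2$ a unit on $\GG_{m}^{j}$ which is constant on each subtorus $t_{a}=1$ is constant.
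A smooth model $X$ of $\mathcal{G}$ would thus be connected with $\cO(X)^{\times}=k^{\times}$.
Then every map $X\to\mathcal{G}$, and hence the identity of $\mathcal{G}$, would factor through $\Spec k$.
But $\mathcal{G}(k)$ has more than one element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:finite}]
Condition (i) implies (ii) by \cite[Theorem 19.3]{MVW}.
For the converse and the cellular case, Proposition \ref{proposition:weights} and Lemma \ref{lemma:collapse}(a) reduce us to showing that every object of $\cP$ has a stable model.
We use induction on the length of the filtration, removing its first term.
It then suffices to find a stable model for the fiber of any map
\[
\alpha\colon\red{X}\to\Sigma^{-j}T^{q}P_{+},
\qquad j\geq -1,
\]
where $X$ is a pointed variety and $P$ is smooth, projective and connected.

If $U$ is a variety and the fiber of a map $U_{+}\to F$ has a stable model, then so does the fiber of its restriction to $\red{U}$.
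This follows from Lemma \ref{lemma:evencofiber}, since the map between the two fibers has cofiber $\one$.
In particular, we may replace $\alpha$ by an extension to $X_{+}$.

Suppose $j\geq 0$.
Regard $\alpha$ as a map $X_{+}\wedge\AA^{j}/\partial\AA^{j}\to T^{q}P_{+}$, and choose $\psi\colon U\times\AA^{j}\to W$ by Proposition \ref{proposition:represent}.
For $j=0$, \eqref{equation:Wtype} identifies $T^{m}\fib(\alpha)$ with the fiber of $U_{+}\to W_{+}$, and Lemma \ref{lemma:collapse}(b) applies.
For $j\geq 1$, the fiber of $U_{+}\to\Sigma^{-j}(W/W^{\circ})$ has a stable model by Proposition \ref{proposition:cube}.
The restriction of this map to $\red{U}$ is $T^{m}\alpha$, so $\fib(\alpha)$ has a stable model.

Suppose $j=-1$.
Smashing $\alpha$ with the pointed space $\GG_{m}$ gives a map $X_{+}\wedge\GG_{m}\to T^{q+1}P_{+}$.
Precompose with $(\GG_{m})_{+}\to\GG_{m}$, and choose $\psi\colon U\times\GG_{m}\to W$ by Proposition \ref{proposition:represent}.
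By Proposition \ref{proposition:attach} the cofiber of $U_{+}\wedge\red{\GG_{m}}\to\red{W}$ has a stable model.
This cofiber is $T$ times the fiber of a map $U_{+}\to\Sigma T^{-1}\red{W}$ whose restriction to $\red{U}$ is equivalent to $T^{m}\alpha$.
Again $\fib(\alpha)$ has a stable model.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:unstable}]
Necessity of (ii) follows as before.
If (ii) holds, Theorem \ref{theorem:finite} gives a stable equivalence between $T^{\wedge n}\wedge\mathcal{X}$ and a pointed smooth affine scheme $X$.
Both spaces are finite.
By Lemma \ref{lemma:desuspend}, this map and its inverse come from mutually inverse unstable maps after $T^{\wedge n'}$-suspension, for all large $n'$.
The space $T^{\wedge n'}\wedge X$ has a smooth affine model by \cite[Theorem 4]{ADO}.

For arbitrary $\mathcal{X}$, Lemma \ref{lemma:projective} shows that $\GG_{m}^{\wedge r}\wedge\mathcal{X}\simeq T^{r}\Sigma^{-r}\mathcal{X}$ lies in $\cP$ for large $r$.
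It then satisfies (ii), and the first part applies.
\end{proof}

\end{document}
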